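\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Nontangential gradient estimates]{Nontangential gradient estimates for $p$-Laplace type problems in convex and $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92, 35J25, 35J57, 42B37}
\keywords{$p$-Laplace system, anisotropic elliptic equations, Neumann problem, regularity problem, Rellich identity, convex domains}

\begin{document}

\begin{abstract}
The Neumann problem with Lebesgue data and the Dirichlet problem with Sobolev data are studied for the $p$-Laplace system and for anisotropic $p$-Laplace equations. In every bounded convex domain, and in every bounded $C^1$ domain, the nontangential maximal function of the gradient is estimated in $L^q$ of the boundary by the corresponding norm of the datum, for all $1<p\le q<\infty$. In this range of $q$, the theorems of Fabes, Jodeit and Rivi\`ere and of Geng and Shen on harmonic functions are thus extended to nonlinear operators.
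\end{abstract}

\maketitle

\section{Introduction}

Our subject is the boundary behavior of the gradient of solutions to
\begin{equation}\label{eq}
\dv\A(\nabla u)=0\qquad\text{in }\Om,
\end{equation}
in the following setting:

\smallskip\noindent
(i) $\Om$ is a bounded connected Lipschitz domain in $\R^n$, $n\ge2$, with outer normal $\nu$ and surface measure $\sigma$;

\noindent
(ii) $u:\Om\to\R^N$ and $\A=DF$, where $F:\R^{N\times n}\to[0,\infty)$ has one of the following forms, for some $p\in(1,\infty)$:
\begin{itemize}
\item[(V)] $N\ge1$ and $F(\xi)=\frac1p|\xi|^p$;
\item[(S)] $N=1$ and $F(\xi)=\frac1pH(\xi)^p$, where $H$ is a norm such that $H^2\in C^2(\R^n\setminus\{0\})$ and $D^2H^2(\xi)$ is positive definite for $\xi\ne0$.
\end{itemize}
Thus \eqref{eq} is the $p$-Laplace system in case (V), and an anisotropic $p$-Laplace equation in case (S).

We ask whether $\nabla u$ is as integrable on $\partial\Om$ as the boundary datum allows. As usual, this is measured by the nontangential maximal function
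\[
(\nabla u)^*(z)=\sup_{\Gamma(z)}|\nabla u|,\qquad
\Gamma(z)=\{x\in\Om:\ |x-z|<(1+a)\dist(x,\partial\Om)\},
\]
where $z\in\partial\Om$ and the aperture $a>0$ is fixed.

For the Laplacian the answer is classical. Fabes, Jodeit and Rivi\`ere \cite{FJR} proved that, in a $C^1$ domain, Neumann data in $L^q$ and Dirichlet data in $W^{1,q}$ give $(\nabla u)^*\in L^q(\partial\Om)$ for every $q\in(1,\infty)$; see \cite{HMT} for domains with normal in VMO. In Lipschitz domains this holds for $q=2$ \cite{JK,Ve}, and the optimal range is $1<q<2+\e$ \cite{DK}. The Neumann problem in convex domains was solved in a larger range by Kim and Shen \cite{KS}, and for all $q\in(1,\infty)$ by Geng and Shen \cite{GS}.

For $p\neq2$, the pointwise information available on $\nabla u$ near $\partial\Om$ concerns more special data. H\"older continuity of the gradient holds for equations with $C^{1,\beta}$ boundary and correspondingly smooth data \cite{Li,An}. For the $p$-Laplace system with $C^{1,\beta}$ boundary and Dirichlet datum, the gradient is bounded, and its H\"older continuity is obtained in \cite{GWZ} if $n=2$ or $p$ is close to $2$. In convex domains the gradient is bounded if the boundary data vanish \cite{CM1,CM2,BL,BDMS,AC}. Lewis and Nystr\"om \cite{LN} obtained nontangential estimates in Lipschitz and $C^1$ domains for positive $p$-harmonic functions that vanish on a portion of the boundary. We have not found in the literature a nonlinear counterpart of the theorems of \cite{FJR} and \cite{GS}, even in a ball. The purpose of this paper is to provide one.

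Consider the Neumann problem
\begin{equation}\label{neu}
\dv\A(\nabla u)=0\ \text{ in }\Om,\qquad \A(\nabla u)\nu=h\ \text{ on }\partial\Om,
\end{equation}
where $h\in L^{p'}(\partial\Om,\R^N)$ has mean value zero and $p'=\frac p{p-1}$. A weak solution is a function $u\in W^{1,p}(\Om,\R^N)$ such that
\begin{equation}\label{weak}
\int_\Om\A(\nabla u)\cdot\nabla\psi\,dx=\int_{\partial\Om}h\cdot\psi\,d\sigma
\qquad\text{for every }\psi\in W^{1,p}(\Om,\R^N).
\end{equation}
It exists and is unique up to an additive constant. Our principal result is the following.

\begin{theorem}[Neumann problems]\label{thm:neu}
Assume that $\Om$ is either convex or of class $C^1$, that $F$ is as in {\rm(V)} or {\rm(S)}, and that $p\le q<\infty$. Let $h\in L^{q/(p-1)}(\partial\Om,\R^N)$ have mean value zero, and let $u$ be a weak solution to \eqref{neu}. Then
\begin{equation}\label{est:neu}
\|(\nabla u)^*\|_{L^q(\partial\Om)}\le C\,\|h\|_{L^{q/(p-1)}(\partial\Om)}^{\frac1{p-1}},
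\end{equation}
with $C=C(n,N,p,F,q,a,\Om)$. Moreover, $\nabla u$ has a nontangential limit at $\sigma$-a.e.\ point of $\partial\Om$, and this limit satisfies $\A(\nabla u)\nu=h$.
\end{theorem}

The same method applies to the Dirichlet problem with differentiable data, often called the regularity problem. We write $\nabla_T$ for the tangential gradient.

\begin{theorem}[Dirichlet problems]\label{thm:dir}
Let $\Om$, $F$ and $q$ be as in Theorem \ref{thm:neu}. Let $f\in W^{1,q}(\partial\Om,\R^N)$, and let $u\in W^{1,p}(\Om,\R^N)$ be the weak solution to \eqref{eq} with trace $f$. Then
\begin{equation}\label{est:dir}
\|(\nabla u)^*\|_{L^q(\partial\Om)}\le C\,\|f\|_{W^{1,q}(\partial\Om)},
\end{equation}
with $C=C(n,N,p,F,q,a,\Om)$. Moreover, $\nabla u$ has a nontangential limit at $\sigma$-a.e.\ point, whose tangential part is $\nabla_Tf$, and \eqref{weak} holds with $h=\A(\nabla u)\nu\in L^{q/(p-1)}(\partial\Om,\R^N)$.
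\end{theorem}

\begin{remark}
Together, the two theorems show that the nonlinear Dirichlet-to-Neumann map is a bijection from $W^{1,q}(\partial\Om,\R^N)$, modulo constants, onto the functions in $L^{q/(p-1)}(\partial\Om,\R^N)$ with mean value zero.
\end{remark}

\begin{remark}
Both estimates fail for $q=\infty$, already for harmonic functions in a disc. Some restriction on the Lipschitz domain is also necessary. If $p=2$ and $q>2$, the real and imaginary parts of $(x_1+ix_2)^{\pi/\omega}$ violate them in a polygon with an angle $\omega$ close to $2\pi$. Exponents $q<p$ are not treated in this paper.
\end{remark}

The linear proofs use layer potentials, or split the solution by splitting the datum. Neither device is available here. Our argument has three parts. First, we prove an exact Rellich identity for weak solutions above a Lipschitz graph. It is obtained from minimality alone, which matters for systems, where smooth approximating solutions are not at hand. Second, we combine this identity with the strict convexity of $F$. A solution with a small datum, near an almost convex boundary, turns out to be close \emph{on the boundary} to a solution with zero datum above a convex graph, and the latter is Lipschitz continuous. This replaces the linear splitting. Third, we bound $(\nabla u)^*$ pointwise by a maximal function of the Cauchy data. The outcome is Theorem \ref{thm:gen}, which covers a class of domains containing both the convex and the $C^1$ ones.

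\section{Background}

\subsection{The integrand}
In both cases (V) and (S),
\begin{gather}
c|\xi|^p\le F(\xi)\le C|\xi|^p,\qquad |\A(\xi)|\le C|\xi|^{p-1},\qquad \A(\xi)\cdot\xi=pF(\xi),\label{F1}\\
c|\xi|^{p-2}\,\mathrm{Id}\le D^2F(\xi)\le C|\xi|^{p-2}\,\mathrm{Id}\qquad\text{for }\xi\ne0.\label{F2}
\end{gather}
By \eqref{F2}, the expression in square brackets below is at least $c(|\xi|+|\xi_0|)^{p-2}|\xi-\xi_0|^2$. Hence, for every $\e>0$,
\begin{equation}\label{F3}
|\xi-\xi_0|^p\le\e\big(|\xi|^p+|\xi_0|^p\big)+C_\e\big[F(\xi)-F(\xi_0)-DF(\xi_0)\cdot(\xi-\xi_0)\big].
\end{equation}
On exchanging $\xi$ and $\xi_0$ and adding, one sees that the bracket may be replaced by $(DF(\xi)-DF(\xi_0))\cdot(\xi-\xi_0)$.

There is $\alpha\in(0,1)$ such that every weak solution to \eqref{eq} in a ball $B_{2r}$ satisfies
\begin{equation}\label{int}
\sup_{B_r}|\nabla u|+r^\alpha[\nabla u]_{C^{0,\alpha}(B_r)}\le C\Big(\fint_{B_{2r}}|\nabla u|^p\,dx\Big)^{1/p}.
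\end{equation}
See \cite{Uh,To,AF} for (V), and \cite{DB,An} for (S).

\subsection{Classes of domains}
Since $\Om$ is a Lipschitz domain, there exist $M\ge1$ and $r_0>0$ with the following property. For each $z\in\partial\Om$ there are orthonormal coordinates $(x',x_n)$ centered at $z$, and an $M$-Lipschitz function $\phi_z:\R^{n-1}\to\R$ with $\phi_z(0)=0$, such that
\[
\Om\cap B(z,r_0)=\{x_n>\phi_z(x')\}\cap B(z,r_0).
\]
We fix such a family of charts, and denote by $B'_\rho$ the ball in $\R^{n-1}$ with center $0$ and radius $\rho$. For an $M$-Lipschitz function $\phi$, set
\[
\kappa(\phi,\rho)=\inf\Big\{\fint_{B'_\rho}|\nabla\phi-\nabla\gamma|\,dx':\ \gamma\text{ is convex and $M$-Lipschitz on }\R^{n-1}\Big\},
\]
and define
\begin{equation}\label{kappa}
\kappa_\Om=\limsup_{\rho\to0^+}\ \sup_{z\in\partial\Om}\kappa(\phi_z,\rho).
\end{equation}
The surface balls $\Delta(z,r)=\partial\Om\cap B(z,r)$ satisfy $\sigma(\Delta(z,r))\approx r^{n-1}$ for $r\le r_0$, with constants depending on $n$ and $M$. The centered Hardy--Littlewood maximal operator on $\partial\Om$ is denoted by $\mathcal M$.

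A constant is called \emph{structural} if it depends only on $n,N,p,F$ and $M$. A change of chart replaces $F$ by its composition with an orthogonal matrix, and this does not affect \eqref{F1}--\eqref{int}. In compactness arguments we tacitly pass to a subsequence along which these matrices converge. Structural constants are therefore the same in all charts.

\subsection{Solutions above a Lipschitz graph}\label{sec:graph}
Let $\phi$ be $M$-Lipschitz, with $\phi(0)=0$. Set
\[
D_\rho=\{x:\ |x'|<\rho,\ 0<x_n-\phi(x')<\rho\},\qquad Q_\rho=B'_\rho\times(0,\rho).
\]
With a function $u$ on $D_\rho$ we associate the function $U(x',y)=u(x',\phi(x')+y)$ on $Q_\rho$. Then $F(\nabla u)$ becomes $L(x',\nabla'U,\partial_yU)$, where
\[
L(x',P,m)=F\big(P-m\otimes\nabla\phi(x'),\,m\big),\qquad P\in\R^{N\times(n-1)},\quad m\in\R^N.
\]
The integrand $L$ does not depend on $y$, and satisfies \eqref{F1}--\eqref{F3} in the variable $(P,m)$, with structural constants. We omit the argument $x'$ and write $DL=(L_P,L_m)$.

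We call $U\in W^{1,p}(Q_\rho,\R^N)$ a \emph{solution in $Q_\rho$} if $u$ is a weak solution to \eqref{eq} in $D_\rho$. Its trace on $B'_\rho\times\{0\}$ is denoted by $f$. A \emph{test function} is a function $\Psi\in W^{1,p}(Q_\rho,\R^N)$ that vanishes near the top and the lateral side of $Q_\rho$. The number
\[
\ell(\psi)=\int_{Q_\rho}DL(\nabla U)\cdot\nabla\Psi\,dx'dy
\]
depends only on the trace $\psi$ of $\Psi$. If $\ell(\psi)=\int_{B'_\rho}g\cdot\psi\,dx'$ for some $g\in L^{p'}_{\rm loc}(B'_\rho)$, we say that $U$ has \emph{flux} $g$. In a chart of $\Om$, \eqref{weak} corresponds to $g=\sqrt{1+|\nabla\phi|^2}\,h$.

Suppose that $U$ has flux $g$ and that $\nabla'f\in L^p_{\rm loc}(B'_\rho)$. We define the \emph{boundary gradient} $\zeta=(\nabla'f,m)$ by letting $m(x')$ be the unique minimizer of $m\mapsto L(x',\nabla'f(x'),m)+g(x')\cdot m$. Equivalently,
\begin{equation}\label{zeta}
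L_m(\zeta)=-g .
\end{equation}
The inequality $L(\zeta)+g\cdot m\le L(\nabla'f,0)$ and \eqref{zeta} give
\begin{equation}\label{zetaequiv}
|\zeta|\approx|\nabla'f|+|g|^{\frac1{p-1}},
\end{equation}
with structural constants. These notions are invariant under scaling: if $U$ and $\phi$ are replaced by $U(r\,\cdot)/(r\tau)$ and $\phi(r\,\cdot)/r$, with $r,\tau>0$, then $\zeta$ is replaced by $\zeta(r\,\cdot)/\tau$. Finally, set
\[
E(\rho)=\Big(\fint_{Q_\rho}|\nabla U|^p\,dx'dy\Big)^{1/p}.
\]

\begin{lemma}\label{lem:weak}
Let $U_j$ be solutions in $Q_\rho$ relative to $M$-Lipschitz functions $\phi_j$, which converge locally uniformly to $\phi$. Assume that $\{U_j\}$ is bounded in $W^{1,p}(Q_\rho)$, and that the fluxes $g_j$ converge to $g$ in $L^1(B'_\rho)$. Then, along a subsequence, $U_j\to U$ weakly in $W^{1,p}(Q_\rho)$ and strongly in $L^p(Q_\rho)$, and the traces converge in $L^p(B'_\rho)$. If $u$ and $D_\rho$ are associated with $U$ and $\phi$, then $u_j\to u$ in $C^1_{\rm loc}(D_\rho)$, and
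\begin{equation}\label{limflux}
\int_{D_\rho}\A(\nabla u)\cdot\nabla\psi\,dx=\int_{B'_\rho}g\cdot\psi(x',\phi(x'))\,dx'
\end{equation}
for every smooth $\psi$ with compact support in $\{|x'|<\rho,\ |x_n-\phi(x')|<\rho\}$.
\end{lemma}

\begin{proof}
The convergences follow from the compactness of the embedding and of the trace, and from \eqref{int}. For large $j$, the identity \eqref{limflux} holds for $u_j$, $\phi_j$ and $g_j$. The fields $\A(\nabla u_j)$, continued by $0$ below the graphs, are bounded in $L^{p'}$ and converge a.e.\ on the support of $\psi$. Hence they converge weakly, and \eqref{limflux} follows.
\end{proof}

\section{Boundary value problems in almost convex domains}

Theorems \ref{thm:neu} and \ref{thm:dir} are special cases of the next result. If $u\in W^{1,p}(\Om,\R^N)$ is a weak solution to \eqref{eq}, we denote its trace by $f$. We denote by $h$ the function in \eqref{weak}, whenever there is one in $L^{p'}(\partial\Om)$. The \emph{datum} $d$ is either of the functions
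\[
d=|h|^{\frac1{p-1}}\quad\text{(Neumann case)},\qquad d=|\nabla_Tf|\quad\text{(Dirichlet case)}.
\]
When both are defined, we set
\[
G=|\nabla_Tf|+|h|^{\frac1{p-1}}.
\]
By \eqref{zetaequiv}, $G\approx|\zeta|$ in every chart. In a chart we also write $d$ for the comparable function $|g|^{1/(p-1)}$ or $|\nabla'f|$, respectively.

\begin{theorem}[Almost convex domains]\label{thm:gen}
Let $F$ be as in {\rm(V)} or {\rm(S)}, and let $p\le q<\infty$. There exists $\delta=\delta(n,N,p,F,M,q)>0$ with the following property. Assume that $\kappa_\Om<\delta$, and let $u\in W^{1,p}(\Om,\R^N)$ be a weak solution to \eqref{eq} whose Neumann or Dirichlet datum $d$ belongs to $L^q(\partial\Om)$. Then $G$ is defined, and
\begin{equation}\label{est:gen}
\|G\|_{L^q(\partial\Om)}+\|(\nabla u)^*\|_{L^q(\partial\Om)}\le C\big(\|d\|_{L^q(\partial\Om)}+\|\nabla u\|_{L^p(\Om)}\big),
\end{equation}
with $C=C(n,N,p,F,q,a,\Om)$. At $\sigma$-a.e.\ point, $\nabla u$ has a nontangential limit $\xi$, whose tangential part is $\nabla_Tf$ and which satisfies $\A(\xi)\nu=h$.
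\end{theorem}

\begin{remark}
One has $\kappa_\Om=0$ if $\partial\Om$ is locally the graph of a Lipschitz function with gradient in VMO, or of the sum of a convex function and a $C^1$ function. The theorem also applies if the local Lipschitz constants are small, depending on $q$. A related notion of closeness to convexity is used in \cite{JLW} for linear estimates in $W^{1,q}(\Om)$.
\end{remark}

\section{A Rellich identity for weak solutions}

The identity below is a nonlinear form of the Rellich identity used in \cite{JK,Ve}. The idea of deriving regularity in Lipschitz domains by comparing a minimizer with its local translates appears in \cite{Sa}.

Let $U$ be a solution in $Q_\rho$, and let $\eta\in C_c^\infty(B'_\rho\times(-\rho,\rho))$ be nonnegative. Set $\eta_0=\eta(\cdot,0)$ and
\[
I=\int_{Q_\rho}\Big[L_P(\nabla U)\cdot(\partial_yU\otimes\nabla'\eta)+\big(L_m(\nabla U)\cdot\partial_yU-L(\nabla U)\big)\partial_y\eta\Big]dx'dy .
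\]

\begin{lemma}\label{lem:rellich}
The solution $U$ has a flux $g\in L^{p'}_{\rm loc}(B'_\rho)$ if and only if $\nabla'f\in L^p_{\rm loc}(B'_\rho)$. In this case,
\begin{equation}\label{rellich}
\int_{B'_\rho}\eta_0\,\big(L(\zeta)+g\cdot m\big)\,dx'=I
\end{equation}
for every $\eta$ as above. Moreover, for either choice of $d$,
\begin{equation}\label{rellichest}
\fint_{B'_{3\rho/4}}|\zeta|^p\,dx'\le C\fint_{B'_\rho}d^p\,dx'+C\,E(\rho)^p,
\end{equation}
with a structural constant $C$.
\end{lemma}

\begin{proof}
\emph{Step 1. Vertical variations.}
For small $|t|$, the map $\Phi_t(x',y)=(x',y+t\eta(x',y))$ is a diffeomorphism of $B'_\rho\times(-\rho,\rho)$. It sends $Q_\rho$ onto $Q^t=\{|x'|<\rho,\ t\eta_0(x')<y<\rho\}$. If $t>0$, let $W=U$. We take $t<0$ only when $\nabla'f\in L^p_{\rm loc}$, and then let $W$ be the continuation of $U$ given by
\[
W(x',y)=f(x')+y\,\mu(x')\quad\text{for }y<0,
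\]
where $\mu\in C_c^\infty(B'_\rho,\R^N)$. In both cases, set $U_t=W\circ\Phi_t$. Then $U_t-U$ is a test function.

Write $(\omega',\omega_n)=(\nabla\eta)\circ\Phi_t^{-1}$. Since $L$ is independent of $y$, a change of variables gives
\[
\int_{Q_\rho}L(\nabla U_t)=\int_{Q^t}\frac{L\big(\nabla'W+t\,\partial_yW\otimes\omega',\ (1+t\omega_n)\partial_yW\big)}{1+t\omega_n}.
\]
The last integrand differs from $L(\nabla W)$ by at most $C|t||\nabla W|^p$, and $(\omega',\omega_n)\to\nabla\eta$ uniformly as $t\to0$. By dominated convergence, the integral equals $\int_{Q^t}L(\nabla W)+tI+o(t)$. On the other hand, by the convexity of $L$, it is at least $\int_{Q_\rho}L(\nabla U)+\ell(U_t(\cdot,0)-f)$. Thus
\begin{equation}\label{var}
\int_{Q^t}L(\nabla W)-\int_{Q_\rho}L(\nabla U)+tI+o(t)\ge\ell\big(U_t(\cdot,0)-f\big).
\end{equation}

\smallskip\noindent
\emph{Step 2. Assume that $\nabla'f\in L^p_{\rm loc}$.}
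For $t<0$ we have $U_t(\cdot,0)-f=t\eta_0\mu$. Dividing \eqref{var} by $|t|$ and letting $t\to0^-$ yields
\begin{equation}\label{out}
I\le\int_{B'_\rho}\eta_0\,L(\nabla'f,\mu)\,dx'+\ell(\eta_0\mu).
\end{equation}
If $\mu$ is supported in an open set where $\eta_0=1$, then \eqref{out}, applied to $\pm\mu$, gives $|\ell(\mu)|\le C(1+\|\mu\|_{L^p}^p)$ with $C$ independent of $\mu$. Hence $\ell$ is represented on smooth functions by some $g\in L^{p'}_{\rm loc}$, and by density $g$ is the flux of $U$. Letting $\mu\to m$ in $L^p_{\rm loc}$ in \eqref{out} proves the inequality ``$\ge$'' in \eqref{rellich}.

\smallskip\noindent
\emph{Step 3. Assume that $U$ has flux $g\in L^{p'}_{\rm loc}$.}
For $t>0$, let $S_t=\{0<y<t\eta_0(x')\}$. Since $U_t(\cdot,0)-f=\int_0^{t\eta_0}\partial_yU\,dy$, the inequality \eqref{var} gives
\begin{equation}\label{in}
\limsup_{t\to0^+}\frac1t\int_{S_t}\big(L(\nabla U)+g\cdot\partial_yU\big)\le I .
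\end{equation}
By Young's inequality, $\frac1t\int_{S_t}|\nabla U|^p$ stays bounded. Hence the functions $P_t=\frac1t\int_0^{t\eta_0}\nabla'U\,dy$ are bounded in $L^p(B'_\rho)$. Moreover,
\[
P_t=\nabla'\Big(\frac1t\int_0^{t\eta_0}U\,dy\Big)-U(\cdot,t\eta_0)\otimes\nabla'\eta_0
\ \longrightarrow\ \nabla'(\eta_0f)-f\otimes\nabla'\eta_0=\eta_0\nabla'f
\]
in the sense of distributions. As $\eta$ is arbitrary, $\nabla'f\in L^p_{\rm loc}$, and $P_t\rightharpoonup\eta_0\nabla'f$ in $L^p$. By convexity and \eqref{zeta},
\[
L(\nabla U)+g\cdot\partial_yU\ge L(\zeta)+g\cdot m+L_P(\zeta)\cdot(\nabla'U-\nabla'f).
\]
Insert this into \eqref{in}. The last term contributes $\int L_P(\zeta)\cdot(P_t-\eta_0\nabla'f)\,dx'$, which tends to $0$. This proves the inequality ``$\le$'' in \eqref{rellich}.

\smallskip\noindent
\emph{Step 4.}
Choose $0\le\eta\le1$ with $\eta_0=1$ on $B'_{3\rho/4}$ and $|\nabla\eta|\le C/\rho$. Then $|I|\le C\rho^{n-1}E(\rho)^p$. In the Neumann case, \eqref{rellichest} follows from \eqref{rellich} and Young's inequality. In the Dirichlet case, we first use \eqref{zeta} and the identity $DL(\zeta)\cdot\zeta=pL(\zeta)$ to write
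\[
L(\zeta)+g\cdot m=L_P(\zeta)\cdot\nabla'f-(p-1)L(\zeta),
\]
and then apply Young's inequality.
\end{proof}

\section{Comparison with solutions above convex graphs}

Convexity enters only through the following lemma.

\begin{lemma}\label{lem:lip}
Let $\phi$ be convex and $M$-Lipschitz, and let $U$ be a solution in $Q_{2\rho}$. If $U$ has flux $0$, or if $f$ is constant, then $\|\nabla U\|_{L^\infty(Q_\rho)}\le C\,E(2\rho)$ with a structural constant $C$.
\end{lemma}

\begin{proof}
We may assume that $\rho=1$ and, if $f$ is constant, that $f=0$.

\smallskip\noindent
\emph{Step 1. Case {\rm(V)}.}
We use the following theorem of Banerjee and Lewis \cite{BL}; for the Dirichlet condition see also \cite{BDMS}. Let $\mathcal O$ be a bounded convex domain and let $z\in\partial\mathcal O$. If $u$ solves the $p$-Laplace system in $\mathcal O\cap B(z,4r)$, with zero Neumann or zero Dirichlet data on $\partial\mathcal O\cap B(z,4r)$, then
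\[
\sup_{\mathcal O\cap B(z,r)}|\nabla u|^p\le\frac C{r^n}\int_{\mathcal O\cap B(z,4r)}|\nabla u|^p\,dx,
\]
where $C$ depends only on $n,N,p$ and an upper bound for $r^n/|\mathcal O\cap B(z,r)|$. We apply it with $\mathcal O=\{x_n>\phi\}\cap B(z,5r)$ and a small structural $r$. Away from the graph we use \eqref{int}.

\smallskip\noindent
\emph{Step 2. Case {\rm(S)}, with $f=0$.}
The De Giorgi estimate for $u^\pm$, continued by $0$ below the graph, and the Poincar\'e inequality give $|u|\le CE(2)$ in $D_{3/2}$. Let $z$ be a point of the graph over $B'_{5/4}$. By convexity, a ball $B(x_0,r)$ touches the graph at $z$ from below. We fix $r$ structural and so small that $B(x_0,2r)\cap\{x_n>\phi\}\subset D_{3/2}$. By \eqref{F2}, the function $r^{-k}-|x-x_0|^{-k}$ is a supersolution to \eqref{eq} for a large structural $k$. The comparison principle gives $|u(x)|\le CE(2)|x-z|$ in $B(x_0,2r)\cap\{x_n>\phi\}$. The Caccioppoli inequality and \eqref{int} now give the claim.

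\smallskip\noindent
\emph{Step 3. Case {\rm(S)}, with flux $0$.}
We follow the subsolution method of \cite{BL}. The boundary computation for the anisotropic co-normal condition is the one used in \cite[Sections 4 and 6]{AC}.

Let $\phi_\e$ and $F_\e$ be the convolutions of $\phi$ and $F$ with a standard radial mollifier of radius $\e$, and let $L_\e$ be the corresponding integrand. Then $\phi_\e$ is convex and $M$-Lipschitz, and $DF_\e(0)=0$. By \eqref{F1} and \eqref{F2},
\[
F_\e(\xi)\approx(\e+|\xi|)^p,\qquad D^2F_\e(\xi)\approx(\e+|\xi|)^{p-2}\,\mathrm{Id},
\]
uniformly in $\e$. Let $U_\e$ minimize $\int_{Q_2}L_\e(\nabla\,\cdot\,)$ among the functions that agree with $U$ on the top and the lateral side of $Q_2$. Then
\begin{equation}\label{approx}
\int_{Q_2}L_\e(\nabla U_\e)\le\int_{Q_2}L_\e(\nabla U)\to\int_{Q_2}L(\nabla U).
\end{equation}
Let $U_0$ be a weak limit point of $\{U_\e\}$. Since $L_\e$ is convex and $DL_\e(\nabla U_0)\to DL(\nabla U_0)$ in $L^{p'}$, we infer from \eqref{approx} that $\int L(\nabla U_0)\le\int L(\nabla U)$. As $U$ has flux $0$, it is the unique minimizer of the limit problem. Hence $U_\e\rightharpoonup U$.

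The function $u_\e$ associated with $U_\e$ and $\phi_\e$ is of class $C^{1,\beta}$ up to the graph, by \cite[Theorem 1.3]{An} (see also \cite{Li}). Since the operator is smooth and nondegenerate, $u_\e$ is smooth up to the graph \cite{LU}. Set
\[
X=DF_\e(\nabla u_\e),\qquad A=D^2F_\e(\nabla u_\e),\qquad w=F_\e(\nabla u_\e).
\]
Then $\nabla X=A\nabla^2u_\e$ and $\nabla w=\nabla^2u_\e\,X$, so that $(\nabla X)X=A\nabla w$. Since $\dv X=0$,
\[
\dv(A\nabla w)=\operatorname{tr}\big((\nabla X)^2\big)=\big|A^{1/2}\,\nabla^2u_\e\,A^{1/2}\big|^2\ge0 .
\]
On the graph, $X$ is tangent. Differentiating the identity $X\cdot\nu=0$ along $X$ gives
\[
A\nabla w\cdot\nu=-(\nabla_T\nu)X\cdot X\le0,
\]
by convexity. Thus $\int A\nabla w\cdot\nabla\psi\le0$ for all nonnegative test functions $\psi$, whether or not they vanish on the graph.

Now $A\nabla w=\widetilde A\nabla Z$, where $Z=w^{2-2/p}$ and $\widetilde A=\frac{p}{2p-2}\,w^{2/p-1}A\approx\mathrm{Id}$. After flattening and an even reflection, $Z$ is a nonnegative subsolution to a uniformly elliptic equation in divergence form. The local maximum principle \cite[Theorem 4.1]{HL}, with exponent $\frac p{2p-2}$, gives
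\[
\sup_{Q_1}|\nabla U_\e|^p\le C\int_{Q_2}L_\e(\nabla U_\e).
\]
The claim follows from \eqref{approx} on letting $\e\to0$.
\end{proof}

The next lemma is the main point of the proof. In it, the Rellich identity provides the convergence of the boundary energies. As in \cite{Vi}, strict convexity then turns weak convergence into strong convergence.

\begin{lemma}\label{lem:comp}
There is a structural constant $K$ with the following property. For every $\e>0$ there exists $\delta\in(0,1)$, depending only on $\e,n,N,p,F$ and $M$, such that, if $U$ is a solution in $Q_4$ and
\[
E(4)\le1,\qquad \kappa(\phi,4)\le\delta,\qquad \fint_{B'_4}d^p\,dx'\le\delta
\]
for one of the two choices of $d$, then
\[
\int_{B'_1\cap\{|\zeta|>K\}}|\zeta|^p\,dx'\le\e .
\]
\end{lemma}

\begin{proof}
The constant $K$ is fixed in Step 2. If the claim fails for some $\e$, there are counterexamples $\phi_j$, $U_j$ with $\delta=1/j$, all with the same choice of $d$. We pass to subsequences without relabeling.

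\smallskip\noindent
\emph{Step 1. The limit solution.}
Choose convex $M$-Lipschitz functions $\gamma_j$ with $\gamma_j(0)=0$ and $\nabla\phi_j-\nabla\gamma_j\to0$ in $L^1(B'_4)$. They converge locally uniformly to a convex $M$-Lipschitz function $\phi$. By convexity, $\nabla\gamma_j\to\nabla\phi$ a.e., and hence $\nabla\phi_j\to\nabla\phi$ a.e.\ in $B'_4$. Let $L_j$ and $L$ be the corresponding integrands. By dominated convergence, on $Q_4$ as well as on $B'_4$,
\begin{equation}\label{Lconv}
\xi_j\to\xi\ \text{in }L^p\quad\Longrightarrow\quad L_j(\xi_j)\to L(\xi)\ \text{in }L^1,\quad DL_j(\xi_j)\to DL(\xi)\ \text{in }L^{p'}.
\end{equation}

By \eqref{rellichest}, the boundary gradients $\zeta_j=(\nabla'f_j,m_j)$ are bounded in $L^p(B'_3)$. After subtracting constants, we may assume that $U_j\to U$ weakly in $W^{1,p}(Q_4)$ and strongly in $L^p(Q_4)$, and that, in $B'_3$,
\[
f_j\to f\ \text{ in }L^p,\qquad \nabla'f_j\rightharpoonup\nabla'f\ \text{ in }L^p,\qquad g_j\rightharpoonup g\ \text{ in }L^{p'}.
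\]
Test the equation for $U_j$ with $\eta(U_j-U)$, where $0\le\eta\in C_c^\infty(B'_3\times(-3,3))$. The boundary term and the term containing $\nabla\eta$ tend to $0$. Using also \eqref{Lconv}, we get
\[
\int_{Q_3}\eta\,\big(DL_j(\nabla U_j)-DL_j(\nabla U)\big)\cdot\nabla(U_j-U)\to0 .
\]
By \eqref{F3}, $\nabla U_j\to\nabla U$ in $L^p(Q_\rho)$ for every $\rho<3$. Hence $U$ is a solution in $Q_3$ relative to $\phi$, with flux $g$. Let $\zeta=(\nabla'f,m)$ be its boundary gradient.

\smallskip\noindent
\emph{Step 2. The choice of $K$.}
Either $g=0$ or $f$ is constant. By Lemma \ref{lem:lip}, $|\nabla U|\le C$ in $Q_{3/2}$, with $C$ structural. Thus $|\nabla'f|\le C$ in $B'_1$. Testing with $\mu(x')(1-y/t)_+$, where $\mu\in C_c^\infty(B'_1,\R^N)$, and letting $t\to0^+$ gives $|\int g\cdot\mu|\le C\|\mu\|_{L^1}$. Hence $|g|\le C$ in $B'_1$. By \eqref{zetaequiv}, there is a structural $K$ such that
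\begin{equation}\label{K}
|\zeta|\le K/2\qquad\text{a.e.\ in }B'_1 .
\end{equation}

\smallskip\noindent
\emph{Step 3. Strong convergence on the boundary.}
Fix $0\le\eta\in C_c^\infty(B'_2\times(-2,2))$ with $\eta_0=1$ in $B'_1$. By Step 1 and \eqref{Lconv}, the right-hand sides of \eqref{rellich} converge. Therefore
\begin{equation}\label{enconv}
\int\eta_0\big(L_j(\zeta_j)+g_j\cdot m_j\big)\,dx'\to\int\eta_0\big(L(\zeta)+g\cdot m\big)\,dx'.
\end{equation}

In the Neumann case, $g_j\to0=g$ in $L^{p'}$, so that $\int\eta_0L_j(\zeta_j)\to\int\eta_0L(\zeta)$. By \eqref{Lconv} and \eqref{zeta}, $DL_j(\zeta)\to(L_P(\zeta),0)$ in $L^{p'}$. Since $\nabla'f_j\rightharpoonup\nabla'f$ and $\{m_j\}$ is bounded in $L^p$,
\[
\int\eta_0\big[L_j(\zeta_j)-L_j(\zeta)-DL_j(\zeta)\cdot(\zeta_j-\zeta)\big]\,dx'\to0 .
\]

In the Dirichlet case, $\nabla'f_j\to0=\nabla'f$ in $L^p$. By \eqref{zeta},
\begin{multline*}
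L_j(\zeta)-L_j(\zeta_j)-DL_j(\zeta_j)\cdot(\zeta-\zeta_j)\\
=\big(L_j(\zeta)+g_j\cdot m\big)-\big(L_j(\zeta_j)+g_j\cdot m_j\big)+(L_j)_P(\zeta_j)\cdot\nabla'f_j .
\end{multline*}
The integral of the right-hand side against $\eta_0$ tends to $0$, by \eqref{Lconv}, \eqref{enconv} and the weak convergence of $g_j$.

In both cases, \eqref{F3} implies that $\zeta_j\to\zeta$ in $L^p(B'_1)$. By \eqref{K}, $|\zeta_j|\le2|\zeta_j-\zeta|$ wherever $|\zeta_j|>K$. Hence $\int_{B'_1\cap\{|\zeta_j|>K\}}|\zeta_j|^p\to0$, a contradiction.
\end{proof}

\section{Pointwise bounds in terms of the Cauchy data}

No convexity is needed in this section. Fix a number $s$ with $\max\{1,p-1\}<s<p$, so close to $p$ that traces of functions in $W^{1,p}(Q_1)$ belong to $L^{\bar s}(B'_1)$, where $\bar s$ is the H\"older conjugate of $s/(p-1)$. This is possible because $\bar s\to p$ as $s\to p$. For a solution with boundary gradient $\zeta$, set
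\[
b(\rho)=\Big(\fint_{B'_\rho}|\zeta|^s\,dx'\Big)^{1/s}.
\]
The following lemma is proved by a compactness and iteration scheme of the kind introduced in \cite{AL}.

\begin{lemma}\label{lem:decay}
Let $U$ be a solution in $Q_R$ with $\zeta\in L^p(B'_R)$. There is a structural constant $C$ such that
\begin{equation}\label{decay}
E(r)\le C\,E(R)+C\sup_{r\le\rho\le R}b(\rho)\qquad\text{for }0<r\le R .
\end{equation}
\end{lemma}

\begin{proof}
We claim that there are structural constants $\theta\in(0,\frac14)$ and $\e_0>0$ such that
\begin{equation}\label{claim}
b(\rho)\le\e_0E(\rho)\quad\Longrightarrow\quad E(\theta\rho)\le\tfrac12E(\rho).
\end{equation}
The number $\theta$ is chosen below. If no $\e_0$ works, by scaling we find solutions $U_j$ in $Q_1$ such that $E_j(1)=1$, $b_j(1)\to0$ and $E_j(\theta)>\frac12$. We normalize them so that $\int_{B'_1}f_j=0$, and assume that $\phi_j\to\phi$ locally uniformly.

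Lemma \ref{lem:weak} applies with $g=0$. The limit $U$ has trace $0$, because $\nabla'f_j\to0$ in $L^s$. By \eqref{limflux}, the continuation of $u$ by $0$ below the graph is a weak solution to \eqref{eq} in the ball $B(0,\frac1{M+1})$. It is of class $C^{1,\alpha}$ there, and vanishes on an open set whose closure contains $0$. Hence $u(0)=0$ and $\nabla u(0)=0$. By \eqref{int}, $|U|\le C\theta^{1+\alpha}$ in $Q_{2\theta}$ if $\theta$ is small, with $C$ structural.

Test the equation for $U_j$ with $\eta^pU_j$, where $\eta$ is a cutoff function between $Q_\theta$ and $Q_{2\theta}$. This gives
\[
\int_{Q_\theta}|\nabla U_j|^p\le C\theta^{-p}\int_{Q_{2\theta}}|U_j|^p+C\|g_j\|_{L^{s/(p-1)}(B'_1)}\|f_j\|_{L^{\bar s}(B'_1)} .
\]
The last term tends to $0$. Thus $\limsup_jE_j(\theta)\le C\theta^\alpha$, which is a contradiction if $C\theta^\alpha<\frac12$. This proves \eqref{claim}.

If the hypothesis in \eqref{claim} fails, then $E(\theta\rho)\le\theta^{-n/p}E(\rho)\le Cb(\rho)$. So, in all cases, $E(\theta\rho)\le\frac12E(\rho)+Cb(\rho)$. Iterating this inequality from $\rho=R$ yields \eqref{decay}.
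\end{proof}

\begin{proposition}\label{prop:nt}
Let $u\in W^{1,p}(\Om,\R^N)$ be a weak solution to \eqref{eq} with $G\in L^p(\partial\Om)$. Then
\begin{equation}\label{cotlar}
(\nabla u)^*\le C\big(\mathcal M(G^s)\big)^{1/s}+C\|\nabla u\|_{L^p(\Om)}\qquad\text{on }\partial\Om,
\end{equation}
with $C=C(n,N,p,F,a,\Om)$. At $\sigma$-a.e.\ point, $\nabla u$ has a nontangential limit $\xi$, whose tangential part is $\nabla_Tf$ and which satisfies $\A(\xi)\nu=h$.
\end{proposition}

\begin{proof}
\emph{Step 1. The maximal function.}
Work in the chart at $z$, with $R=r_0/(M+2)$. Then $b(\rho)\le C(\mathcal M(G^s)(z))^{1/s}$ for $\rho\le R$. Let $x\in\Gamma(z)$ and $r=2(M+1)|x-z|$. If $r\le R$, the ball $B(x,\frac12\dist(x,\partial\Om))$ lies in $D_r$ and has radius comparable to $r$. Hence $|\nabla u(x)|\le CE(r)$ by \eqref{int}, and we apply \eqref{decay}. If $r>R$, then $\dist(x,\partial\Om)$ is bounded below, and \eqref{int} alone suffices.

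\smallskip\noindent
\emph{Step 2. Nontangential limits.}
Fix a chart. Almost every point is a point of differentiability of $\phi$ and a Lebesgue point of $\nabla'f$, $g$ and $|\zeta|^s$, at which \eqref{zeta} holds. Translate such a point to the origin, and let
\[
\xi=\big(\nabla'f(0)-m(0)\otimes\nabla\phi(0),\ m(0)\big),\qquad \Pi=\{x_n>\nabla\phi(0)\cdot x'\}.
\]
By \eqref{zeta}, the linear function $x\mapsto\xi x$ has trace $\nabla'f(0)x'$ and flux $g(0)$ on $\partial\Pi$.

By \eqref{decay}, $E(r)$ is bounded as $r\to0$. Hence the rescaled solutions
\[
u_r(x)=\frac1r\Big(u(rx)-\fint_{B'_r}f\,dx'\Big)
\]
satisfy the assumptions of Lemma \ref{lem:weak} in each $Q_k$, along any sequence $r\to0$. A subsequence converges in $C^1_{\rm loc}(\Pi)$ to a solution $v$ with the same trace and the same flux as $\xi x$. Continue $v$ by $\xi x$ outside $\Pi$. By \eqref{limflux}, this gives a weak solution to \eqref{eq} in $\R^n$, and the averages of $|\nabla v|^p$ over the balls $B(0,k)$ are bounded in $k$. Letting the radius tend to infinity in \eqref{int}, we find that $\nabla v$ is constant. Thus $\nabla v=\xi$.

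It follows that $\nabla u_r\to\xi$ locally uniformly in $\Pi$ as $r\to0$. If $x\to0$ within $\Gamma(0)$, then $x/|x|$ eventually stays in a compact subset of $\Pi$. Hence $\nabla u(x)=\nabla u_{|x|}(x/|x|)\to\xi$. The stated properties of $\xi$ follow from its definition and \eqref{zeta}.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}

The passage from a comparison estimate to $L^q$ bounds follows the real variable method of Caffarelli and Peral \cite{CP}, which was adapted to linear boundary value problems by Shen \cite{Sh}. We use it in the stopping time form of Acerbi and Mingione \cite{AM}.

\begin{proof}[Proof of Theorem \ref{thm:gen}]
\emph{Step 1. Reduction.}
By Lemma \ref{lem:rellich} and a partition of unity, $G$ is defined and
\begin{equation}\label{Gp}
\|G\|_{L^p(\partial\Om)}\le C\big(\|d\|_{L^p(\partial\Om)}+\|\nabla u\|_{L^p(\Om)}\big).
\end{equation}
Proposition \ref{prop:nt} gives the assertion on nontangential limits. Since $q>s$, the operator $\mathcal M$ is bounded on $L^{q/s}(\partial\Om)$. Hence, by \eqref{cotlar}, it suffices to estimate $\|G\|_{L^q}$. In view of \eqref{Gp}, we may assume that $q>p$.

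Let $\e>0$, to be fixed in Step 4, and let $\delta$ be given by Lemma \ref{lem:comp}. If $\kappa_\Om<\delta$, there is $R\le r_0/(M+2)$ such that $\kappa(\phi_z,\rho)\le\delta$ for all $z\in\partial\Om$ and $\rho\le R$. Set
\[
J(z,r)=\fint_{\Delta(z,r)}\big(G^p+\delta^{-1}d^p\big)\,d\sigma,\qquad
\lambda_0^p=R^{-n}\|\nabla u\|_{L^p(\Om)}^p+\sup_{z\in\partial\Om,\ r\ge R/20}J(z,r).
\]
By \eqref{Gp}, $\lambda_0\le C(\|d\|_{L^p}+\|\nabla u\|_{L^p})$, where $C$ also depends on $\delta$ and $R$. In Steps 2 and 3, all constants are structural.

\smallskip\noindent
\emph{Step 2. Stopping radii.}
Let $\lambda>\lambda_0$, and let $z$ be a Lebesgue point of $G^p$ with $G(z)>\lambda$. The set of radii $r$ with $J(z,r)>\lambda^p$ is nonempty and contained in $(0,R/20)$. So there is $r_z<R/20$ such that
\begin{equation}\label{stop}
J(z,r_z)>\lambda^p,\qquad J(z,r)\le\lambda^p\quad\text{for }r\ge2r_z .
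\end{equation}
In the chart at $z$, the graph over $B'_\rho$ contains $\Delta(z,\rho)$ and is contained in $\Delta(z,(M+1)\rho)$, for $\rho\le R$. Thus \eqref{stop} gives
\[
b(\rho)\le C\lambda,\qquad \fint_{B'_\rho}d^p\,dx'\le C\delta\lambda^p\qquad\text{for }2r_z\le\rho\le R .
\]
Also, $E(R)\le C\lambda_0$. By Lemma \ref{lem:decay}, $E(20r_z)\le C\lambda$. Therefore, for a large structural $C_1$, Lemma \ref{lem:comp} applies to $U(5r_z\,\cdot)/(5r_zC_1\lambda)$. Scaling back, we obtain a structural $K_1\ge1$ such that
\begin{equation}\label{local}
\int_{\Delta(z,5r_z)\cap\{G>K_1\lambda\}}G^p\,d\sigma\le C\e\,\lambda^p\sigma(\Delta(z,r_z)).
\end{equation}

\smallskip\noindent
\emph{Step 3. Level sets.}
Write $\Delta=\Delta(z,r_z)$. The points where $G\le\lambda/4$ contribute at most $\frac14\lambda^p\sigma(\Delta)$ to $\int_\Delta G^p$. The points where $d\le\delta\lambda/4$ contribute at most the same amount to $\delta^{-1}\int_\Delta d^p$. Hence the first inequality in \eqref{stop} yields
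\[
\lambda^p\sigma(\Delta)\le2\int_{\Delta\cap\{G>\lambda/4\}}G^p\,d\sigma+\frac2\delta\int_{\Delta\cap\{d>\delta\lambda/4\}}d^p\,d\sigma .
\]
By Vitali's lemma, there are pairwise disjoint balls $\Delta(z_i,r_{z_i})$ such that the balls $\Delta(z_i,5r_{z_i})$ cover $\{G>\lambda\}$ up to a null set. Summing \eqref{local} over $i$ gives, for all $\lambda>\lambda_0$,
\begin{equation}\label{good}
\int_{\{G>K_1\lambda\}}G^p\,d\sigma\le C_2\,\e\Big(\int_{\{G>\lambda/4\}}G^p\,d\sigma+\frac1\delta\int_{\{d>\delta\lambda/4\}}d^p\,d\sigma\Big).
\end{equation}

\smallskip\noindent
\emph{Step 4. Conclusion.}
For $T>\lambda_0$, let $Y_T=\int_{\partial\Om}G^p\min\{G,T\}^{q-p}\,d\sigma$, which is finite by \eqref{Gp}. Multiply \eqref{good} by $(q-p)\lambda^{q-p-1}$ and integrate over $(\lambda_0,T)$. By Fubini's theorem,
\[
K_1^{p-q}\,Y_T-\lambda_0^{q-p}\int_{\partial\Om}G^p\,d\sigma
\le C_2\,\e\Big(4^{q-p}\,Y_T+\frac1\delta\Big(\frac4\delta\Big)^{q-p}\int_{\partial\Om}d^q\,d\sigma\Big).
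\]
Now fix $\e$ so that $C_2\,\e\,(4K_1)^{q-p}=\frac12$. This determines $\delta=\delta(n,N,p,F,M,q)$. The term containing $Y_T$ on the right can be absorbed. Letting $T\to\infty$, and using \eqref{Gp} and the bound for $\lambda_0$, we obtain
\[
\|G\|_{L^q(\partial\Om)}\le C\big(\|d\|_{L^q(\partial\Om)}+\|\nabla u\|_{L^p(\Om)}\big).
\]
The proof is complete.
\end{proof}

\section{Convex and $C^1$ domains: proof of Theorems \ref{thm:neu} and \ref{thm:dir}}

\begin{proof}[Proof of Theorems \ref{thm:neu} and \ref{thm:dir}]
If $\Om$ is convex, the functions $\phi_z$ can be chosen convex, and we take $\gamma=\phi_z$ in the definition of $\kappa(\phi_z,\rho)$. If $\Om$ is of class $C^1$, they can be chosen with $\nabla\phi_z$ continuous at $0$, uniformly in $z$, and we take $\gamma(x')=\nabla\phi_z(0)\cdot x'$. In both cases $\kappa_\Om=0$. Hence Theorem \ref{thm:gen} applies for every $q\in[p,\infty)$.

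It remains to bound the energy in \eqref{est:gen}. For the Neumann problem, take $\psi=u-\fint_\Om u$ in \eqref{weak}. The trace and Poincar\'e inequalities give
\[
\|\nabla u\|_{L^p(\Om)}^{p-1}\le C\|h\|_{L^{p'}(\partial\Om)}\le C\|h\|_{L^{q/(p-1)}(\partial\Om)} .
\]
For the Dirichlet problem, $u$ minimizes $\int_\Om F(\nabla\,\cdot\,)$ among the functions with trace $f$. Comparison with an extension of $f$ gives
\[
\|\nabla u\|_{L^p(\Om)}\le C\|f\|_{W^{1,p}(\partial\Om)}\le C\|f\|_{W^{1,q}(\partial\Om)} .
\]
The estimates \eqref{est:neu} and \eqref{est:dir} follow. The remaining assertions are contained in Theorem \ref{thm:gen}.
\end{proof}

\end{document}
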